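\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbf R}
\newcommand{\C}{\mathbf C}
\newcommand{\g}{\mathfrak g}
\newcommand{\T}{\mathcal T}
\newcommand{\I}{\mathcal I}
\newcommand{\LL}{\mathcal L}

\begin{document}
\title{Renormalization and holography}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We classify the perturbative conformal field theories that deform a generalized free scalar field of irrational dimension, in $d\ge3$ spacetime dimensions, without adding new states. Each of them is the boundary theory of a local Lagrangian on anti-de Sitter space of dimension $d+1$, and every invariant interaction can be renormalized so as to give one. For these fields this proves the conjecture of Heemskerk, Penedones, Polchinski and Sully, to all orders and for correlation functions of any number of points. We assume no bound on spins and no Mellin representation.
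\end{abstract}

\section{Introduction}

Borcherds \cite{B} builds a perturbative quantum field theory out of a propagator and a Lagrangian. This paper is about the converse question: given only the propagator and the axioms, what theories are there? His propagators need not satisfy a field equation, and the best known example of this is the conformal generalized free field. Here it has been conjectured \cite{HPPS} that the answer is again given by local Lagrangians, but on a spacetime with one more dimension. We first make the terms precise.

Throughout, $d\ge3$, the number $\Delta>d/2-1$ is irrational, and $\nu=\Delta-d/2$. Minkowski space $\R^d$ has signature $(-,+,\dots,+)$ and causal order $\le$. Schwartz functions on it are called sources. The conformal algebra $\g=\mathfrak{so}(2,d)$ acts on sources so that a field paired with them has dimension $\Delta$.

\begin{definition}
The algebra $\T$ is the tensor algebra on symbols $T_n(F)$, where $n\ge1$ and $F$ is a symmetric Schwartz function on $(\R^d)^n$. Each tensor product is completed to a space of Schwartz functions. We put
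\[O(f)=T_1(f),\qquad S(f)=1+\sum_{n\ge1} i^nT_n(f^{\otimes n})/n!,\]
and define an involution by $S(f)^*=S(\bar f)^{-1}$. The \textbf{causality ideal} is the closed ideal generated by the coefficients of
\begin{equation}\label{causal}
S(f+g+h)-S(f+g)S(g)^{-1}S(g+h),
\end{equation}
for compactly supported sources such that no point in the support of $f$ is $\le$ a point in the support of $h$.
\end{definition}

So $T_n$ stands for the time-ordered product of $n$ copies of the field $O$. As in \cite{B}, and in the usual holographic dictionary \cite{W}, these products are part of the data.

\begin{definition}
The \textbf{generalized free field} is the Gaussian field whose 2-point function is a positive multiple of $(x^2)^{-\Delta}$. Its Feynman and retarded propagators $G_F$ and $G^r$ are fixed by homogeneity. The algebra $\T$ acts on its Fock space, with $S(f)$ acting as $e^{-G_F(f,f)/2}\,{:}e^{iO(f)}{:}$. We write $\omega_0$ for the vacuum state, $N$ for the left ideal that kills the vacuum vector $\Omega_0$, and $J\subset N\cap N^*$ for the kernel of the representation.
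\end{definition}

\begin{definition}\label{cft}
A \textbf{perturbative conformal field theory} is a linear map $\omega:\T\to\C[[\lambda]]$, with continuous coefficients, constant term $\omega_0$ and $\omega(1)=1$, that satisfies the following conditions.
\begin{itemize}
\item It is Hermitian and $\g$-invariant, and vanishes on the causality ideal.
\item Factorization: each coefficient of $\log\omega(S(f))$, as a series in $\lambda$, is a polynomial in $f$.
\item No new states: if $a\in\T[[\lambda]]$, $k\ge1$, and $\omega(ua)$ is divisible by $\lambda^k$ for all $u\in\T$, then $\omega(a^*a)$ is divisible by $\lambda^{k+1}$.
\end{itemize}
\end{definition}

Factorization says that only finitely many connected correlation functions appear at each order. It is a weak form of the counting rule of a large $N$ expansion, in which $\lambda$ is the inverse of the number of colors. The last condition says that $O$ is the only single-trace operator. If it failed, then $\lambda^{-k/2}a$ would give a state of nonzero norm that is orthogonal to all states of the free theory as $\lambda\to0$. It holds whenever the operators and the vacuum are formal power series on the original Fock space, since the free states are dense there.

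No polynomial in $O$ and its derivatives has dimension $d$, so there are no conformally invariant Lagrangians on $\R^d$. The ones we need live on anti-de Sitter space $M$ of dimension $d+1$, and involve a scalar field $\phi$ with free field equation $\nabla^2\phi=\Delta(\Delta-d)\phi$.

\begin{definition}\label{lag}
Let $\hat A_n$ be the ring of polynomials in $n$ vectors $P_i\in\R^{1,d}$, modulo the $P_i^2$ and the components of $\sum P_i$. For each $n\ge3$ choose a homogeneous basis for the elements of $\hat A_n$ fixed by $\mathfrak{so}(1,d)$ and by permutations, and represent it by invariant polynomials. Replacing $P_i^{\otimes j}$ by the symmetrized covariant derivative $\nabla^j\phi$ turns these into invariant Lagrangian densities on $M$. Their real span is the space $\LL$ of \textbf{interactions}.
\end{definition}

This is the usual list of interactions modulo total derivatives and the free field equation. For example, the only cubic one is $\phi^3$, and the quartic ones correspond to symmetric polynomials in the Mandelstam variables.

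\begin{theorem}\label{main}
Every $L\in\lambda\LL[[\lambda]]$ can be renormalized on $M$ so that its boundary theory, with $O$ rescaled by any $Z\in1+\lambda\R[[\lambda]]$, is a perturbative conformal field theory $\omega_{L,Z}$. The map $(L,Z)\mapsto\omega_{L,Z}$ is a bijection onto the set of all perturbative conformal field theories.
\end{theorem}

The renormalization is chosen once and for all, independently of $L$.

Heemskerk, Penedones, Polchinski and Sully \cite{HPPS} conjectured that a conformal field theory with a large $N$ expansion and a large gap in its single-trace spectrum has a local dual. They tested this for one scalar field by counting the first order solutions of the 4-point crossing equation, for $d=2$ and $4$, assuming bounded spin. The 4-point function has since been studied by means of Mellin amplitudes \cite{P}, at one loop \cite{AABP}, by the inversion formula \cite{CH}, and by dispersive bounds that apply when the gap is finite \cite{CMRS}. Fitzpatrick and Kaplan \cite{FK} argued for the general statement, assuming polynomially bounded Mellin amplitudes. We know of no earlier proof for all orders and all numbers of points. These two extensions cannot be separated, as the 4-point function at high orders depends on the other functions at lower orders.

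In the other direction, renormalization on $M$ has been studied in \cite{DR,BBMS}. For ordinary fields in flat space, a perturbation theory based on the axioms for retarded products goes back to Steinmann \cite{St}. General deformation theories for quantum fields are set up in \cite{Ho,Ha}.

The proof has two halves. In sections \ref{ads} and \ref{boundary} we construct $\omega_{L,Z}$ by the method of Epstein and Glaser \cite{EG}. Following \cite{B} we use only a causal order and a propagator of positive energy, and this lets us treat the boundary of $M$ as part of spacetime. The only anomaly turns out to be a change in $\Delta$, and a mass counterterm cancels it.

In the remaining sections we show that the lowest order difference between two theories comes from an interaction. Causality forces this difference to be a polynomial in the momenta once their lengths are fixed. The special conformal transformations then force the coefficients to be integrals of Bessel functions, and the variable of integration is the extra dimension.

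We do not treat rational $\Delta$, where time-ordered products can have further anomalies, or $d=2$. The full conjecture of \cite{HPPS} also allows a stress tensor and other single-trace fields, which are not covered here. All series are formal.

\section{Renormalization on anti-de Sitter space}\label{ads}

We construct time-ordered products for interactions that extend up to the boundary. Divergences at infinity then become a problem about extending distributions, just like the ultraviolet ones.

Let $\bar M$ be the product of the time axis and the hemisphere $\{(y,\varrho)\in S^d:\varrho\ge0\}$, with the causal order of the metric $-dt^2+dy^2+d\varrho^2$. Its interior $M$ carries this metric divided by $\varrho^2$. The simply connected group of $\g$ acts on $\bar M$ with two orbits, $M$ and $\partial M$. Every point lies in a Poincar\'e chart $\{(x,z):z\ge0\}$, where the metric is $(dx^2+dz^2)/z^2$ and the causal order is the flat one. We identify Minkowski space with the boundary of one chart by
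\begin{equation}\label{chart}
x=(\sin t,y_1,\dots,y_{d-1})/(\cos t+y_d).
\end{equation}
A source then extends by zero to a smooth function on $\partial M$ supported in $|t|\le\pi$.

Write $\phi=\varrho^\Delta\varphi$, or $z^\Delta\varphi$ in a chart, where $\varphi$ is smooth on $\bar M$. We recall the free field \cite{BF,DF}. Its normalized positive frequency modes are $\varphi=\psi_\alpha=(2E_\alpha)^{-1/2}e^{-iE_\alpha t}\pi_\alpha(y)$. Here the $\pi_\alpha$ are orthonormal polynomials on the ball for the weight $(1-|y|^2)^\nu$, and $E_\alpha=\Delta+\deg\pi_\alpha$. By Markov's inequality each derivative of $\psi_\alpha$ is bounded by a power of $E_\alpha$. The 2-point function $\sum\psi_\alpha\otimes\bar\psi_\alpha$ is a multiple of the boundary value of
\[\sigma^{-\Delta}\,{}_2F_1\Bigl(\tfrac\Delta2,\tfrac{\Delta+1}2;\nu+1;\tfrac{\varrho^2\varrho'^2}{\sigma^2}\Bigr),\qquad\sigma=\cos(t-t')-y\cdot y'.\]
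At spacelike separated points $\sigma>\varrho\varrho'$, so it is smooth and symmetric there, even on the boundary. The restriction of $\varphi$ to $\partial M$ is the generalized free field $O$.

By a \textbf{functional} we mean a polynomial in $\varphi$ whose kernels are compactly supported distributions, such that its derivatives under time translation all have order bounded by one constant. Evaluate such a kernel on positive frequency modes of total energy $E$ and negative frequency modes of total energy $E'$. Integration by parts in time shows that the result is $O((1+E+E')^c(1+|E-E'|)^{-j})$ for some $c$ and all $j$. In the same way, the derivatives of a functional along positive frequency modes decrease rapidly with the total energy. So the Wick product
\[F\star F'=\sum_{j}\frac1{j!}\sum_{\alpha_1,\dots,\alpha_j}F^{(j)}(\psi_{\alpha_1},\dots,\psi_{\alpha_j})\,F'^{(j)}(\bar\psi_{\alpha_1},\dots,\bar\psi_{\alpha_j})\]
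converges. It makes the functionals into an associative algebra on which $\g$ acts by derivations. Functionals with spacelike separated supports commute, as one sees by inserting factors $e^{-\varepsilon E_\alpha}$ and letting $\varepsilon\to0$.

Let $D$ be the space of finite-particle vectors in Fock space that are smooth for the generator $H$ of time translations. By the same estimate, normal ordering represents functionals by continuous operators on $D$.

For $f\in C_c^\infty(\partial M)$ let $u_f^r$ and $u_f^a$ be the retarded and advanced solutions with boundary source $f$, normalized by $u_f^r-u_f^a=i[\phi,O(f)]$. In a chart they are the two causal prescriptions for $\int\hat f(p)u_p\,dp$, where
\[u_p=c\,e^{ip\cdot x}z^{d-\Delta}\mathsf k(z\sqrt{p^2}),\qquad\mathsf k(w)=w^\nu K_\nu(w),\]
and $c$ is real and nonzero. They have asymptotic expansions in the powers $z^{\Delta+j}$ and $z^{d-\Delta+j}$, $j=0,1,\dots$. An invariant density with $e$ factors of the first kind and $l$ of the second therefore expands in the terms $z^{\kappa+j-1}dz$, where
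\begin{equation}\label{kappa}
\kappa=(e-l)\Delta+(l-1)d.
\end{equation}
This number is irrational unless $e=l$, and positive if $e=l\ge2$. So if $e+l\ge3$ there is no term $dz/z$. All integrals up to $z=0$ will mean Hadamard finite parts. In the absence of this term they do not depend on the coordinates, and we can integrate by parts.

An \textbf{argument} is a pair $a=(g,f)$. Here $f\in C_c^\infty(\partial M)$, and $g=\sum g_iK_i$ is a finite sum, with $g_i\in C_c^\infty(\bar M)$ and the $K_i$ in the basis of $\LL$. We write $g[\phi]=\sum\int g_iK_i(\phi)$.

\begin{theorem}\label{measure}
There is a formal series $C=\sum_{m+l\ge1}C_{m,l}$, where $C_{m,l}$ has degree $m$ in $g$ and $l$ in $f$, such that $S(g,f)=\exp C$ has the following properties. (The exponential uses the ordinary product.)
\begin{enumerate}
\item $C_{m,l}$ is a functional supported in the support of its argument, and is a distribution in all its variables. Its part that is multilinear in $g_1K_1,\dots,g_mK_m$, for $m\ge1$, has degree at most $\sum\deg K_i-l$ in $\varphi$.
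\item $S(0,f)=S_0(f)=\exp(i\varphi(f)-G_F(f,f)/2)$, and to first order in $g$ we have $S(g,f)=S_0(f)\star(1+ig[\phi+u_f^r])$.
\item $S(a+b)=S(a)\star S(b)$ if no point in the support of $a$ is $\le$ a point in the support of $b$.
\item $S(a)^*\star S(a)=1$ for real $a$.
\item $C$ is $\g$-invariant, apart from the terms that contain neither $f$ nor $\varphi$.
\end{enumerate}
\end{theorem}

\begin{proof}
For $m\le1$ we take (2) as the definition. Property (3) then follows from the supports of $u^r_f$ and $u^a_f$, because conjugation by $S_0(f)$ shifts $\phi$ by $u_f^r-u_f^a$. The other properties are clear.

For $m\ge2$ we use induction on $m$, and for each $m$ induction on $l$. We regard the part of $C_{m,l}$ of degree $e$ in $\varphi$ as a distribution on $\bar M^m\times(\partial M)^l\times\bar M^e$. It is to be supported where each of the last $e$ points is one of the first $m+l$.

If the first $m+l$ points are not all equal, then those equal to a maximal one are not $\le$ any of the others. So (3) determines $C_{m,l}$ off the total diagonal. The various formulas for it agree on overlaps, by associativity and spacelike commutativity, as in \cite{EG}. Each formula is a sum over connected graphs made from earlier terms of $C$. The non-invariant constant terms cannot occur in these graphs, so each formula is invariant. The degree bound is also preserved, since attaching a vertex $\varphi(f)$ just trades one $\varphi$ for one $f$. It remains to extend across the two orbits in the diagonal, and we always extend 0 by 0.

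The interior orbit occurs only for $l=0$. Invariant distributions correspond, by fixing the first point, to distributions in the other points that are invariant under the stabilizer $\mathfrak{so}(1,d)$. So we have to extend across one point. In a chart our formulas hold on cones with this point as vertex, and can be patched by a partition of unity that is homogeneous of degree 0. Its derivatives grow polynomially at the vertex, so an extension exists. The failure of invariance is a 1-cocycle of $\mathfrak{so}(1,d)$ with values in a finite-dimensional space of distributions supported at the point. It is a coboundary by Whitehead's lemma, so there is an invariant extension, which we symmetrize.

For the boundary orbit we work in a chart and divide out by translations. This leaves a distribution on some $\R^b\setminus0$, supported where all the coordinates $z$ are non-negative. It is homogeneous of degree $\kappa-b$, with $\kappa$ as in (\ref{kappa}). By \cite[3.2.3, 3.2.4]{Hor} it has a unique homogeneous extension unless $\kappa$ is an integer $\le0$. If $\kappa=0$ there is one numerical obstruction, and if this vanishes the extension is unique up to a multiple of the delta function.

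A homogeneous extension with $\kappa\notin\{-1,-2,\dots\}$ is $\g$-invariant. Indeed, its Lorentz variation is supported at 0 and has degree $\kappa-b$. So it vanishes, either by homogeneity or because the Lorentz algebra has no nonzero characters. Its special conformal variation is then translation invariant, supported at 0, and of degree $\kappa+1-b$, so it also vanishes. Extensions in different charts agree by uniqueness. When $\kappa=0$ they differ by locally constant multiples of the invariant term $\int_{\partial M}g_1\cdots g_mf\varphi$, and can be made to agree because $\partial M$ is simply connected.

There are only two exceptional cases. If $e=l=0$ we take any extension. If $e=l=1$ then $\kappa=0$, and we have to cancel the obstruction. Off the diagonal (4) holds by (3), and it expresses $C_{m,1}+C_{m,1}^*$ by earlier terms that are invariant everywhere. So the obstruction is purely imaginary. Now add $i\mu\int g_1\cdots g_m\phi^2$ to $C_{m,0}$, with $\mu$ real, which preserves all its properties. Off the diagonal this changes $C_{m,1}$ by $2i\mu\int g_1\cdots g_m\phi\,u_f^r$, together with a term that has an invariant extension. The integrand contains a nonzero real multiple of $g_1\cdots g_mf\varphi\,dz/z$. So the obstruction changes by a nonzero real multiple of $i\mu$, and a suitable $\mu$ cancels it.

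Finally, the term of degree $(m,l)$ in $S^*\star S$ is Hermitian and supported on the diagonal, and it satisfies (1) and (5). Subtracting half of it from $C_{m,l}$ gives (4).
\end{proof}

Property (3) implies the three-term relation (\ref{causal}) for arguments $a,b,c$ in place of $f,g,h$. To see this near any configuration of points, split $b$ into the points in the future of some point of $a$ and the rest, and apply (3) to each factor.

\section{The boundary theory}\label{boundary}

We now find the vacuum of an interaction and check the conditions of definition \ref{cft}. The main extra fact we obtain is that null vectors of the free theory deform to null vectors.

\begin{lemma}\label{onto}
Every vector of $D$ is $a\Omega_0$ for some $a\in\T$.
\end{lemma}

\begin{proof}
By Wick's theorem and the kernel theorem it is enough to do one-particle vectors. We identify these with functions of $p$ on the forward cone, so that $O(f)\Omega_0$ is the restriction of the Fourier transform of $f$.

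If $\operatorname{Im}t=\varepsilon>0$, then the point (\ref{chart}) has imaginary part in the forward cone, and $|\cos t+y_d|\ge\varepsilon^2/2$. The vector $O(t,y)\Omega_0$ is a constant times $(\cos t+y_d)^{-\Delta}e^{-ip\cdot x}$. So each of its derivatives in $p$ is bounded on the cone by a power of $1/\varepsilon$.

Take the modes to be spherical harmonics of degree $\ell$ times Jacobi polynomials of degree $j$ in $|y|^2$. The squared amplitude of such a mode on the boundary is
\[\frac{\Gamma(j+\nu+1)\,\Gamma(j+\ell+\Delta)}{\Gamma(\nu+1)^2\,j!\,\Gamma(j+\ell+d/2)},\]
which is at least a power of $1/E_\alpha$. The corresponding basis vector, times this amplitude, is a Fourier coefficient of $O(t,y)\Omega_0$. Computing it with $\varepsilon=1/E_\alpha$ shows that the derivatives of the basis vector are bounded by powers of $E_\alpha$. Hence smooth vectors have bounded derivatives on the closed cone. They are also stable under multiplication by $p$, since the momenta are in $\g$. So they extend to Schwartz functions by Whitney's theorem.
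\end{proof}

Fix a real function $\chi(t)$ of compact support that is 1 for $|t|\le5$. For sources supported in $|t|<5$ define operators on $D[[\lambda]]$ by
\[S_L(f)=S(\chi L,0)^{-1}S(\chi L,Zf).\]
They are unitary for real $f$ and satisfy the causal relation. By the kernel theorem they give a $*$-representation of $\T$ that kills the causality ideal.

\begin{theorem}\label{exist}
There is a unit vector $\Omega\in\Omega_0+\lambda D[[\lambda]]$ such that $\omega_{L,Z}(a)=\langle\Omega,a\Omega\rangle$ is a perturbative conformal field theory. Every element of $N$ is the constant term of some $a\in\T[[\lambda]]$ with $a\Omega=0$.
\end{theorem}

\begin{proof}
For $\xi\in\g$ let $\hat\xi$ be its generator on Fock space. By property (5) of theorem \ref{measure}, $i[\hat\xi,S_L(f)]$ is the variation of $S_L(f)$ when $\xi$ acts on both $f$ and $\chi$. Write $\xi\chi=\chi_++\chi_-$, with $\chi_\pm$ supported in $\pm t\ge5$. By the causal relation, adding $\varepsilon\chi_+$ to $\chi$ has no effect. Adding $\varepsilon\chi_-$ conjugates $S_L(f)$ by
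\[S(\chi L,0)^{-1}S((\chi+\varepsilon\chi_-)L,0)=1+i\varepsilon V_\xi+\cdots.\]
So the action of $\xi$ on $f$ alone is implemented by the symmetric operator $\hat\xi_L=\hat\xi+V_\xi$. In particular we get $H_L=H+O(\lambda)$. As $H$ is invertible on the orthogonal complement of $\Omega_0$ in $D$, Rayleigh--Schr\"odinger perturbation theory gives a unit eigenvector $\Omega$ of $H_L$.

A continuous operator commuting with all the $S_L(f)$ is a scalar. To check this, note that its lowest coefficient commutes with the free operators $O(f)$, and these include the creation and annihilation operators of each mode $\alpha$. Indeed we can take $f$ to be a spherical harmonic times a function of $t$ whose Fourier transform is $(\cos\pi E-\cos\pi E_\alpha)/(E\mp E_\alpha)$ times that of a narrow bump function. So the lowest coefficient is a scalar, and we subtract it and repeat.

The complexification of $\g$ is generated by elements $\xi$ with $[H,\hat\xi]=\pm\hat\xi$. For these, $[H_L,\hat\xi_L]\mp\hat\xi_L$ is a scalar, which we absorb into $\hat\xi_L$. If $\hat\xi_L\Omega$ were nonzero, its lowest coefficient would be an eigenvector of $H$ with eigenvalue $\pm1$. There is no such eigenvector, as $\Delta$ is irrational. The same applies to the adjoint, so $\omega_{L,Z}$ is $\g$-invariant.

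At each order in $\lambda$, property (1) shows that $S(\chi L,Zf)$ is $S_0(f)$ times a polynomial in $f$ and $\varphi$. The vectors $\Omega$ and $S(\chi L,0)\Omega$ have finitely many particles at each order. This gives factorization. There are no new states because everything acts on $D[[\lambda]]$. The last statement follows by solving $a\Omega=0$ one order at a time, using lemma \ref{onto}.
\end{proof}

The field in the presence of a source $f$ is
\[O_f(h)=-i\frac{d}{d\varepsilon}S(f)^{-1}S(f+\varepsilon h)\Big|_{\varepsilon=0}.\]
In the free theory it acts as $O(h)+G^r(h,f)$.

\begin{lemma}\label{variation}
Adding $\lambda^kK$ to $L$ and $\lambda^kc$ to $Z$ changes $\omega_{L,Z}$ by $\lambda^k\eta_{K,c}+O(\lambda^{k+1})$. The form $\eta_{K,c}$ is linear in $(K,c)$, does not depend on $k$, $L$ or $Z$, and satisfies
\[\eta_{K,c}(O_f(h))=2c\,G^r(h,f)+\int_MK'(u_f^r)\,u_h^a,\]
where $K'(u)w$ is the derivative of $K$ at $u$ in the direction $w$.
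\end{lemma}

\begin{proof}
The first statement holds because $\omega_{L,Z}$ is given by a fixed power series in $L$ and $Z-1$. By property (2), the first order change in $O_f(h)$ due to $K$ is
\[\int\chi K'(\phi+u_f^r)u_h^r+i\Bigl[O(h),\int\chi K(\phi+u_f^r)\Bigr]=\int\chi K'(\phi+u_f^r)u_h^a.\]
Its vacuum expectation is its value at $\phi=0$, and $\chi=1$ on the support of that integrand. The change in $\Omega$ contributes a term independent of $f$, which vanishes because an invariant 1-point function is zero. Rescaling multiplies $G^r$ by $Z^2$.
\end{proof}

\section{First order deformations}

We show that the lowest order difference between two theories is determined by a sequence of analytic functions of spacelike momenta.

\begin{definition}
A \textbf{first order deformation} is a continuous, Hermitian, $\g$-invariant linear form $\eta$ on $\T$ that vanishes on 1, on the causality ideal, and on $N^*N$.
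\end{definition}

In particular it vanishes on the ideal $J^2$.

\begin{lemma}\label{tangent}
If $\omega=\omega_{L,Z}+\lambda^k\eta+O(\lambda^{k+1})$ is a perturbative conformal field theory, then $\eta$ is a first order deformation, and $\eta(S(f))/\omega_0(S(f))$ is a polynomial in $f$.
\end{lemma}

\begin{proof}
Lift $a_0\in N$ to an element $a$ as in theorem \ref{exist}. Then $\omega(ua)=\lambda^k\eta(ua_0)+O(\lambda^{k+1})$ for all $u$. As there are no new states, $\eta(a_0^*a_0)=0$. By polarization $\eta$ vanishes on $N^*N$. The rest follows by subtracting the conditions for the two theories.
\end{proof}

The \textbf{retarded functions} of $\eta$ are defined by
\[\eta(O_f(h))=\sum_n r_n(h,f,\dots,f)/(n-1)!.\]
They are real and $\g$-invariant, and $r_1=0$. By causality $r_n$ is supported where $x_j\le x_1$ for all $j$. Its Fourier transform $\hat r_n$, a distribution on the space $\sum p_i=0$, is therefore the boundary value of a function holomorphic in a tube. So $r_n$ is determined by the restriction of $\hat r_n$ to any non-empty open set. Let $v_n$ be the restriction to the set $U$ where all the $p_i$ are spacelike.

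\begin{lemma}\label{sym}
The distribution $v_n$ is symmetric and real analytic. In the situation of lemma \ref{tangent} it vanishes for large $n$.
\end{lemma}

\begin{proof}
If $\hat f$ has spacelike support then $O(f)\in J$. So $S(f)=\omega_0(S(f))(1+\gamma(f))$, where $\gamma(f)$ has coefficients in $J$. If $\hat h$ also has spacelike support, then modulo $J^2$ and scalars $O_f(h)$ is $-i$ times the derivative of $\gamma(f)$ in the direction $h$. So the $v_n$ are the Taylor coefficients of $-i\eta(S(f))/\omega_0(S(f))$. This proves symmetry and the last statement.

By symmetry, for each $i$ the distribution $v_n$ agrees with the Fourier transform of something supported in the cone where all $x_j\le x_i$. Its analytic wave front set lies in each of these cones, up to a common sign \cite[8.4.8]{Hor}. Modulo translations their intersection is 0.
\end{proof}

\begin{lemma}\label{zero}
Suppose that a $\g$-invariant tempered distribution has Fourier transform supported where at least one of the momenta $p_1,\dots,p_m$ is zero. Then it vanishes.
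\end{lemma}

\begin{proof}
On the open set where $p_2,\dots,p_m$ are nonzero, the distribution is a polynomial in $x_1$. A special conformal generator raises the degree in $x_1$ by one. So the leading term $q$, of degree $j$, is killed by $2x_1^\mu(j+\Delta)-x_1^2\partial^\mu$. Contracting with $x_1$ gives $(j+2\Delta)x_1^2q=0$, so $q=0$. Hence the distribution vanishes on this open set, and we continue with $p_2,\dots,p_m$.
\end{proof}

\begin{lemma}\label{unique}
A first order deformation whose functions $v_n$ all vanish is zero.
\end{lemma}

\begin{proof}
We know that $\eta(O_f(h))=0$ for all $f$ and $h$. Let $\rho$ be a coefficient of $O_f(h)-O(h)-G^r(h,f)$, for compactly supported sources, so that $\rho\in J$. If $g$ is supported outside the future of $f$ and $h$, then $O_{f+g}(h)=S(g)^{-1}O_f(h)S(g)$ modulo the causality ideal. So $\eta(S(g)^{-1}\rho S(g))=0$. As $\eta$ vanishes on $J^2$ we may replace $S(g)$ here by $e^{iO(g)}$. Hence the symmetric distribution
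\[\beta(x_1,\dots,x_m)=\eta([\dots[\rho,O(x_1)],\dots,O(x_m)])\]
vanishes when all the $x_i$ are outside some translate of the forward cone. Its Fourier transform vanishes when any $p_i$ is spacelike. A distribution supported in a forward cone whose Fourier transform vanishes on an open set is zero. Applying this to one variable at a time gives $\beta=0$.

Now expand $\beta$ as a sum of terms with some fields to the left of $\rho$ and the others to the right. Modulo $J^2$ the fields on each side commute. As $\eta(N^*N)=0$, the momenta on the left lie in one closed light cone and those on the right in the opposite one. So the Fourier supports of different terms meet only where some $p_i=0$, and each term is supported there. Each term is invariant as a distribution in all its variables, including those of $\rho$, so it vanishes by lemma \ref{zero}. Since every element of $\T$ is a polynomial in $O$ modulo $J$, we conclude that $\eta$ vanishes on the closed ideal generated by the elements $\rho$.

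We work modulo this ideal. The antisymmetric part of the bilinear term of $O_f(h)$ shows that $[O(f),O(h)]$ is a scalar. The equation $\partial_sS(sf)=iS(sf)O_{sf}(f)$ shows that $S(f)$ is a series in $O(f)$. So if $\eta\ne0$, the first nonzero distribution $\eta(O(x_1)\cdots O(x_n))$ is symmetric, and $n\ge2$. On its Fourier support, for each $i\ne j$, either $p_i$ is in one closed light cone or $p_j$ is in the opposite one. If some $p_i$ were outside the first cone, then all the others would be in the second, contradicting $\sum p_i=0$. So all the $p_i$ are in the first cone, and hence are 0. This contradicts lemma \ref{zero}.
\end{proof}

\section{Polynomial dependence on the momenta}

We fix $n\ge3$ and show that $v=v_n$ is a polynomial in the momenta, with coefficients depending on $s_i=k_i^2=p_i^2$. Let $A$ be the ring of polynomials on the complex space $\sum p_i=0$. Let $Y_s$ be the subscheme where the $s_i$ have given values, and let $\bar A=A/(s_1,\dots,s_n)$ be the coordinate ring of $Y_0$. The differentials $ds_i$ are independent wherever the $p_i$ are all nonzero and not all parallel.

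Let $\Upsilon$ be the connected set of $k\in(0,\infty)^n$ whose coordinates are not all equal. Over it we choose real momenta $p(k)\in U$ as follows. For $j\ge3$ take $p_j=k_je_1$, where $e_1$ is a spacelike unit vector. Take $p_1=\alpha e_1+w$, where $w$ is in a Lorentzian plane orthogonal to $e_1$ and has first light-cone coordinate 1. The values of $k_1$ and $k_2$ determine $\alpha$ and $w$ analytically. The vectors $p_1$ and $p_2$ are then independent.

If $n=3$, Lorentz invariance shows that $v$ is a function of $k$ near these points. For the rest of this section $n\ge4$.

For a 3-dimensional Lorentzian subspace $E\subset\R^d$, let $R_E(q)$ be the infinitesimal rotation that takes $p$ to the cross product of the projections $q_E$ and $p_E$. It kills $q$ and has eigenvalues 0 and $\pm(q_E^2)^{1/2}$. For $i\ne j$ let $X=X_{ij}^E$ be the polynomial vector field that applies $R_E(p_i+p_j)$ to $p_i$ and $p_j$ and fixes the other momenta. It is tangent to each $Y_s$. Its flow is complete, because it is linear for fixed $q=p_i+p_j$. We fix finitely many spaces $E$ whose volume elements span $\Lambda^3\R^d$. If $p_i$ and $p_j$ are independent, the vectors $R_E(q)p_i$ then span their orthogonal complement.

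The next lemma is the bound on spins that is usually assumed. The use of complex boosts is as in \cite{BEG}.

\begin{lemma}\label{spin}
There is an integer $b$ such that for each of these vector fields
\begin{equation}\label{ode}
X\prod_{m=1}^b(X^2-m^2q_E^2)\,v=0.
\end{equation}
\end{lemma}

\begin{proof}
By symmetry take $(i,j)=(1,2)$. Let $r'$ be $r_n$ with its first two variables exchanged. Then $r_n$ and $r'$ are supported where $x_1-x_2$ is in the forward and backward cones respectively, and both have Fourier transform $v$ on $U$.

Let $p_3,\dots,p_n$ range over a small open set on which they and $q_E$ are spacelike. Write $p_1$ in a Lorentz frame, depending smoothly on $q$, whose first two axes span the plane in $E$ orthogonal to $q_E$. Let $p_\pm$ be its light-cone coordinates in this plane, and smear in all the other variables with a test function of compact support. We get two tempered distributions in $(p_+,p_-)$, of order bounded independently of the test function. They are boundary values of functions holomorphic where $\operatorname{Im}p_\pm>0$ and where $\operatorname{Im}p_\pm<0$.

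If $p_+p_-<0$ then $p_1$ and $p_2$ are both spacelike, so the two distributions agree there. Fix $p_+>0>p_-$. The point $(\zeta p_+,\zeta^{-1}p_-)$ is in one tube for $\operatorname{Im}\zeta>0$, in the other for $\operatorname{Im}\zeta<0$, and in the region of agreement for real $\zeta\ne0$. By the edge of the wedge theorem we get a holomorphic function of $\zeta\in\C^*$. It is bounded by a constant times a fixed power of $(|\zeta|+|\zeta|^{-1})/|\sin\arg\zeta|$, so it is a Laurent polynomial of bounded degree.

As $X=\pm(q_E^2)^{1/2}\zeta\partial_\zeta$, this proves (\ref{ode}) on an open subset of $U$. The operator has polynomial coefficients, so the equation holds for $\hat r_n$ in its tube and hence on all of $U$.
\end{proof}

\begin{lemma}\label{ci}
The elements $s_1,\dots,s_n$ are a regular sequence in $A$. If $\zeta_1,\dots,\zeta_n\in\C$ are not all equal, then no nonzero element of $\bar A$ is killed by all the components of $\sum\zeta_ip_i$. If the $s_i$ are nonzero and not all equal, then $Y_s$ is reduced and irreducible.
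\end{lemma}

\begin{proof}
The part of $Y_0$ where exactly $m$ of the vectors are nonzero, and these are not all parallel, has dimension $m(d-1)-d$. The part where all are parallel has dimension at most $d+n-3$, which is less than $n(d-1)-d$. So $Y_0$ is a complete intersection whose smooth points with independent $ds_i$ are dense. In particular it is reduced.

At such a point the conormal vectors have the form $(c+a_ip_i)_i$, with $c\in\C^d$ and $a_i\in\C$. If $\sum\zeta_ip_i$ vanished on a component, then $(\zeta_iw)_i$ would be conormal for every $w\in\C^d$. So $(\zeta_i-\zeta_j)w$ would be in the span of $p_i$ and $p_j$, which is impossible for $\zeta_i\ne\zeta_j$ since $d\ge3$. This proves the second statement.

For the third, suppose that $s_1\ne s_2$, and project $Y_s$ to the product $\Sigma$ of the complex spheres $p_j^2=s_j$, $j\ge3$. With $q=-p_3-\dots-p_n$, the fiber is
\begin{equation}\label{fiber}
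p_1^2=s_1,\qquad 2q\cdot p_1=q^2+s_1-s_2.
\end{equation}
It is empty if $q=0$, and otherwise is a non-empty quadric of dimension $d-2$. So $Y_s$ is a complete intersection, and every component dominates $\Sigma$. The generic fiber is smooth and irreducible, so $Y_s$ is reduced and irreducible.
\end{proof}

\begin{lemma}\label{poly}
Suppose that the $s_i$ are nonzero and distinct, and that no sum $\sum\pm\sqrt{s_i}$ vanishes. Then every holomorphic germ $v$ on $Y=Y_s$ that satisfies the equations (\ref{ode}) is the germ of a polynomial.
\end{lemma}

\begin{proof}
The variety $Y$ is smooth. Let $Y'$ be the open subset where no two of the $p_i$ are parallel and they do not all lie in a plane. Here the fields $X$ span the tangent space. Indeed, if a covector $(x_i)$ kills them all, then each $x_i-x_j$ is in the span of $p_i$ and $p_j$, so the lines $x_i+\C p_i$ meet in pairs. They are not coplanar, so they have a common point, and the covector is conormal to $Y$.

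Along a flow line, (\ref{ode}) is an ordinary differential equation with constant coefficients. So
\begin{equation}\label{flow}
v(e^{tX}p)=\sum_{m=0}^{2b}c_m(t,q_E^2)\,(X^mv)(p),
\end{equation}
with entire functions $c_m$. Where $q_E^2\ne0$, both $c_m$ and the flow are algebraic in $p$ and $\zeta=\exp(t(q_E^2)^{1/2})$. Choose fields $X_1,\dots,X_r$ that form a basis at $p\in Y'$. By differentiating and iterating (\ref{flow}), we write $v(e^{t_1X_1}\cdots e^{t_rX_r}p)$ as a finite linear combination of derivatives of $v$ at $p$, with coefficients that are entire in $t$.

This has two consequences. First, a solution at $p$ extends to a neighborhood whose size is locally uniform in $p$, so $v$ continues along every path in $Y'$. Second, for generic $p$ the coefficients are algebraic in the variables $\zeta$, so $v$ is an algebraic function. (This step is a case of the separate algebraicity principle of \cite{SS}.)

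Next we show that $v$ is single-valued. Let $\Sigma'\subset\Sigma$ be the set where $q\ne0$ and no two of $p_3,\dots,p_n$ are parallel. Its complement has codimension at least 2, so $\Sigma'$ is simply connected. Over a point of $\Sigma'$, only finitely many points of the fiber (\ref{fiber}) lie outside $Y'$. For the condition on parallel vectors this is clear. If all the $p_i$ lie in a plane, then this is the plane of $p_3$ and $p_4$. It is non-degenerate, since otherwise $p^2$ would be the square of a linear form on it and some $\sum\pm\sqrt{s_i}$ would vanish. So (\ref{fiber}) has at most two solutions in it.

Hence $Y'\to\Sigma'$ is a surjective submersion with connected general fiber. By Nori's lemma \cite[1.5]{N}, for such a morphism of smooth varieties the fundamental group of a general fiber maps onto the kernel of $\pi_1(Y')\to\pi_1(\Sigma')$. For $d\ge4$ the general fiber is a complex sphere of dimension at least 2 with finitely many points removed, so it is simply connected. For $d=3$ it lies in a single flow line $\C^*$, on which $v$ is a Laurent polynomial in $\zeta$. In either case $v$ has no monodromy, so it is a rational function, regular on $Y'$.

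By (\ref{flow}) it is also regular at any point that some flow moves into $Y'$. This includes all points over $\Sigma'$ at which $p_1$ and $p_2$ are not parallel. The remaining points have codimension at least 2, so $v$ is a polynomial.
\end{proof}

By lemma \ref{ci}, $A$ is a free module over $\C[s_1,\dots,s_n]$. Choose a homogeneous basis $h_a$ that is the union of a set of Lorentz invariants and a basis of a sum of non-trivial irreducible representations. The $h_a$ restrict to bases of $\bar A$ and of the coordinate ring of each $Y_s$.

\begin{theorem}\label{expansion}
Near the points $p(k)$, $k\in\Upsilon$, we have $v=\sum h_a(p)F_a(k)$. The sum is finite and contains only invariant $h_a$, and the $F_a$ are uniquely determined real analytic functions on $\Upsilon$.
\end{theorem}

\begin{proof}
Take a complex polydisc around $p(k)$ with the $s_i$ among its coordinates. As each $Y_s$ is reduced and irreducible, the $h_a$ are linearly independent on each slice with fixed $s$. So for a finite set of indices, the $s$ for which $v$ is in the span of these $h_a$ form a closed analytic set. By lemma \ref{poly} these countably many sets cover all generic $s$. By Baire's theorem one of them is everything, and the coefficients are then holomorphic and unique. Uniqueness shows that they patch together over $\Upsilon$ and that only invariants occur. The same finite set works everywhere because $\Upsilon$ is connected.
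\end{proof}

For $n=3$ the theorem holds with the single term $h=1$. By dilation invariance $F_a$ is homogeneous of degree $n\Delta-(n-1)d-\deg h_a$.

\section{The extra dimension}

We use the special conformal transformations to identify the functions $F_a$, and then show that $v$ comes from an interaction on $M$. Put
\[\vartheta_i=k_i\partial_{k_i},\qquad B_i=\partial_{k_i}^2+(1-2\nu)k_i^{-1}\partial_{k_i}.\]
Then $B_i\mathsf k(k_iz)=z^2\mathsf k(k_iz)$, so we can think of $B_i$ as the square of the depth at which the $i$th field interacts. Call a function of $k$ \textbf{local} if it is killed by all sufficiently long products of the operators $B_i-B_1$. Local functions are preserved by $B_i$, $\vartheta_i$ and $s_i$, because $[B_i,\vartheta_i]=2B_i$ and $[B_i,s_i]=4\vartheta_i+4-4\nu$.

\begin{lemma}\label{local}
The functions $F_a$ are local.
\end{lemma}

\begin{proof}
Lift the $h_a$ to homogeneous invariant polynomials in $n$ independent momenta. Then $\sum h_aF_a$ is Lorentz invariant and homogeneous. For such a function the special conformal Ward identity \cite{BMS} says that its image under
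\[\mathcal K^\mu=\sum_i\bigl(2(\Delta-d)\partial_i^\mu-2(p_i\cdot\partial_i)\partial_i^\mu+p_i^\mu\partial_i^2\bigr)\]
vanishes on $\sum p_i=0$. A direct calculation gives
\[\mathcal K^\mu(hF)=-\sum_ip_i^\mu h\,B_iF-2\sum_i(\partial_i^\mu h)\,\vartheta_iF+(\mathcal K^\mu h)F.\]
For $n=3$ this gives $B_1F=B_2F=B_3F$ at once.

For $n\ge4$ we use descending induction on $m=\deg h_a$. Expand the Ward identity in the basis, and take the coefficients of the basis elements of degree $m+1$. The $F_a$ of larger degree contribute local functions, and those of smaller degree contribute nothing. So the vector of the $F_a$ of degree $m$ is mapped to a vector of local functions by a matrix $\mathcal M(B_1,\dots,B_n)$, where $\mathcal M(\zeta)$ is multiplication by $\sum\zeta_ip_i$ from $\bar A_m$ to $\bar A_{m+1}\otimes\C^d$. By Cramer's rule each maximal minor of this matrix takes each such $F_a$ to a local function. By lemma \ref{ci} the minors have no common zero unless all the $\zeta_i$ are equal. By the Nullstellensatz they generate an ideal containing a power of the ideal $(\zeta_i-\zeta_1)$, so $F_a$ is local.
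\end{proof}

This argument is modeled on the step in the theorem of Coleman and Mandula \cite{CM} where a commutator lowers the order of an operator. For $j\ge0$ put
\[\I_j(k)=\int_0^\infty z^{j-d-1+n(d-\Delta)}\prod_i\mathsf k(k_iz)\,dz.\]
There is no term $dz/z$, by (\ref{kappa}). For $n=3$ these are among the triple-$K$ integrals of \cite{BMS}.

\begin{lemma}\label{bessel}
Each local real analytic function $F$ on $\Upsilon$ that is homogeneous of degree $n\Delta-(n-1)d-j$ equals $q(\vartheta_2,\dots,\vartheta_n)\I_j$ for a unique polynomial $q$.
\end{lemma}

\begin{proof}
For $Q\subset\{2,\dots,n\}$ define $\I_j^Q$ by replacing $\mathsf k(w)$ by $w^\nu I_\nu(w)$ in the factors with $i\in Q$. It converges at infinity if $\sum_{i\in Q}k_i<\sum_{i\notin Q}k_i$, and in particular in the chamber $k_1>k_2+\dots+k_n$. We have $B_i\I_j^Q=\I_{j+2}^Q$. So $B_i-B_1$ takes $q(\vartheta)\I_j^Q$ to $q'(\vartheta)\I_{j+2}^Q$, where $q'$ is the difference of $q$ in $\vartheta_i$ with step 2.

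We first show that if $\sum_Qq_Q(\vartheta)\I_j^Q$ extends from the chamber to an analytic function on $\Upsilon$, then $q_Q=0$ for $Q\ne\emptyset$. If not, take $Q$ maximal with $q_Q\ne0$. Put $k_i=1$ for $i\in Q$ and $k_i=\varepsilon$ for the other $i\ge2$, with $\varepsilon$ small. Decrease $k_1$ to the point of $\Upsilon$ where $\I_j^Q$ stops converging. The other terms that occur have index sets not containing $Q$, so they converge beyond this point. Now apply a product of operators $B_i-B_1$ that turns $q_Q$ into a nonzero constant, followed by a high power of $B_1$. The term of $Q$ becomes a nonzero multiple of an integral of a positive function, and this integral tends to infinity. This is a contradiction. The same operators show that $q(\vartheta)\I_j\ne0$ if $q\ne0$. So all the functions $\vartheta^\gamma\I_j^Q$, for monomials $\vartheta^\gamma$ in $\vartheta_2,\dots,\vartheta_n$, are linearly independent.

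Next consider Euler's equation and the equations $B_iF=B_1F$. Their symbols $\sum k_i\xi_i$ and $\xi_i^2-\xi_1^2$ have no nontrivial common zero when $k$ is in the chamber. They define a ring of dimension $2^{n-1}$, so there are at most $2^{n-1}$ independent solutions.

If $F$ is killed by all products of $b+1$ of the operators $B_i-B_1$, then each product of $b$ of them takes $F$ to a solution of this kind. By induction on $b$, the space of such $F$ with given homogeneity has dimension at most $2^{n-1}$ times the number of monomials of degree at most $b$ in $n-1$ variables. So the functions $\vartheta^\gamma\I_j^Q$ with $|\gamma|\le b$ are a basis. By the first part only $Q=\emptyset$ occurs in $F$.
\end{proof}

A \textbf{vertex of weight} $j$ is an $n$-linear differential operator $V$ on the Poincar\'e chart, with values in densities, that is $z^{j-d-1}dz\,dx$ times a polynomial in the operators $z\partial_x$ and $z\partial_z$ acting on the $n$ arguments. Its \textbf{amplitude} $\I(V)$ is the integral over $z$, at $x=0$, of $V(u_{p_1},\dots,u_{p_n})$. If $V$ has order at most $m$, its terms of order $m$ give a symbol $\sigma_m(V)\in\hat A_n\otimes\C$, with $P_i=(p_i,\tau_i)$.

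The operator $z\partial_z$ acts on $u_{p_i}$ as $\vartheta_i+d-\Delta$. So $h_a\vartheta^\gamma\I_{j+\deg h_a}$ is the amplitude of a vertex of weight $j$ whose symbol is a nonzero multiple of $h_a(p)\tau^\gamma$. We call these the normal vertices. By lemmas \ref{local} and \ref{bessel}, $v$ is the amplitude of a vertex of weight 0 near the points $p(k)$.

\begin{lemma}\label{symbol}
If $\sigma_m(V)=0$ then $\I(V)$ is the amplitude of a vertex of the same weight and of order less than $m$. If $n\ge4$ and $\I(V)=0$ near the points $p(k)$, then $\sigma_m(V)=0$.
\end{lemma}

\begin{proof}
The relations $\sum P_i$ and $P_i^2$ are the symbols of total derivatives and of the free field equation, and these have amplitude zero. This proves the first statement.

The elements $h_a(p)\tau^\gamma$ span $\hat A_n\otimes\C$, since $s_i=-\tau_i^2$ and $\tau_1=-\tau_2-\dots-\tau_n$ in this ring. So by the first statement and induction on $m$, $\I(V)$ is the amplitude of a combination of normal vertices whose part of order $m$ has symbol $\sigma_m(V)$. The amplitudes of the normal vertices are linearly independent, by the uniqueness in theorem \ref{expansion} and lemma \ref{bessel}. This proves the second statement.
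\end{proof}

For $K\in\LL\otimes\C$ of degree $n$, the $n$th derivative $K^{(n)}$ is a $\g$-invariant vertex of weight 0.

\begin{theorem}\label{contact}
There is a unique $K\in\LL\otimes\C$ of degree $n$ with $v=\I(K^{(n)})$ near the points $p(k)$.
\end{theorem}

\begin{proof}
If $n=3$ then $v$ is a multiple of $\I_0\ne0$, which comes from $\phi^3$. So suppose that $n\ge4$. Uniqueness follows from lemma \ref{symbol}.

For existence we show by induction on $m$ that any symmetric, conformally invariant amplitude $\I(V)$, with $V$ of weight 0 and order at most $m$, comes from $\LL\otimes\C$. By complete reducibility we may assume that $V$ is symmetric and Lorentz invariant. It is also invariant under translations and dilations. So if $\xi$ is a special conformal generator, the Lie derivative $\xi V$ is translation invariant, and is a vertex of weight 1 and order at most $m$.

The map from sources to solutions commutes with $\g$, and we can integrate by parts. So $\I(\xi V)$ is, up to sign, the conformal variation of $\I(V)$, which is zero. By lemma \ref{symbol}, $\sigma_m(\xi V)=0$.

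Now regard the symbol of $V$ as a section of the homogeneous vector bundle on $M$ whose fiber is the degree $m$ part of $\hat A_n\otimes\C$. We have shown that this section is killed by all of $\g$. So its value at a point is fixed by the stabilizer $\mathfrak{so}(1,d)$. By definition \ref{lag} it is the symbol of $K^{(n)}$ for some $K\in\LL\otimes\C$. The vertex $V-K^{(n)}$ has symbol zero and invariant amplitude, so lemma \ref{symbol} and the induction hypothesis finish the proof.
\end{proof}

\section{The classification}

We put the pieces together, first for one order and then for all orders.

\begin{theorem}\label{first}
Let $\eta$ be a first order deformation with only finitely many nonzero functions $v_n$. Then $\eta=\eta_{K,c}$ for unique $K\in\LL$ and $c\in\R$.
\end{theorem}

\begin{proof}
The forms $\eta_{K,c}$ are first order deformations, by theorem \ref{exist} and lemmas \ref{variation} and \ref{tangent}. By lemma \ref{variation} their retarded functions are $r_2=2cG^r$ and, for $n\ge3$,
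\[r_n(h,f_2,\dots,f_n)=\int_MK^{(n)}(u_h^a,u_{f_2}^r,\dots,u_{f_n}^r),\]
where only the part of $K$ of degree $n$ contributes. For compactly supported sources the integrand has compact support in the chart. Taking Fourier transforms gives the integral $\I(K^{(n)})$ in the tube. This converges exponentially at $z=\infty$, both there and near $U$, since each $\sqrt{p_i^2}$ has positive real part. So, with a suitable normalization of the Fourier transform, the functions $v_n$ of $\eta_{K,c}$ are the amplitudes $\I(K^{(n)})$.

The function $v_2$ of $\eta$ is Lorentz invariant and homogeneous, so it is a multiple of $(p^2)^\nu$. So is the Fourier transform of $G^r$, and this fixes $c$. For each $n\ge3$, theorem \ref{contact} gives a unique $K$ of degree $n$ whose function $\hat r_n$ agrees with that of $\eta$ on an open set, and hence everywhere. As the retarded functions are real, uniqueness shows that $K$ and $c$ are real. Only finitely many degrees occur. If we add these up, then $\eta-\eta_{K,c}$ has all $v_n$ equal to zero, and it vanishes by lemma \ref{unique}.
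\end{proof}

\begin{proof}[Proof of theorem \ref{main}]
The theories $\omega_{L,Z}$ were constructed in theorem \ref{exist}. Let $\omega$ be any perturbative conformal field theory, and suppose that we have found $L$ and $Z$ with $\omega\equiv\omega_{L,Z}$ modulo $\lambda^k$. For $k=1$ we can take $L=0$ and $Z=1$. By lemmas \ref{tangent} and \ref{sym}, the coefficient of $\lambda^k$ in $\omega-\omega_{L,Z}$ satisfies the hypothesis of theorem \ref{first}. So it is $\eta_{K,c}$ for unique $K$ and $c$. By lemma \ref{variation}, adding $\lambda^kK$ to $L$ and $\lambda^kc$ to $Z$ makes the congruence hold modulo $\lambda^{k+1}$, and no other choice of these coefficients does so. By induction $\omega=\omega_{L,Z}$ for exactly one pair $(L,Z)$.
\end{proof}

\begin{corollary}
Every perturbative conformal field theory is positive, in the sense that $\omega(a^*a)$ is zero or has positive leading coefficient. If two such theories agree modulo $\lambda^k$, then their retarded functions at order $k$ differ by a rescaling of $O$ and finitely many contact Witten diagrams.
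\end{corollary}

\begin{proof}
We have $\omega(a^*a)=\langle a\Omega,a\Omega\rangle$ by theorems \ref{main} and \ref{exist}. The second statement follows from theorem \ref{main} and lemma \ref{variation}.
\end{proof}

\end{document}
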